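\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=26mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
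\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fw}{\mathfrak w}
\numberwithin{equation}{section}
\title[Subgroups of Chevalley groups over profinite rings]
{Subgroups of Chevalley groups over finite and profinite rings and their homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\bG$ be a split adjoint simple group, and let $R$ be a finite or
profinite commutative ring in which $2$ and $3$ are units.
We prove a sandwich theorem for all closed subgroups $\Gamma$ of $\bG(R)$.
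If $c$ is a discriminant formed from adjoint traces of $\Gamma$, then
$\Gamma$ contains the commutator subgroup of the congruence subgroup of
level $c^N$ over its own trace ring. The exponent $N$ depends only on the
root system. This extends the Larsen--Pink theorem from fields to rings.
It follows that every continuous homomorphism $\Gamma\to\bG(R')$ comes
from a ring homomorphism, modulo the annihilator of the $N$th power of any
discriminant of its image. We also prove strong approximation for finitely
generated Zariski-dense groups at all maximal ideals of the trace ring
prime to $6$, in any Krull dimension.
\end{abstract}

\maketitle

\section{Introduction and main results}

We describe arbitrary closed subgroups of adjoint Chevalley groups over
finite and profinite commutative rings, together with their homomorphisms.
Such a subgroup need not contain a root element. The ring of root
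parameters is replaced by the ring generated by the adjoint traces, and
the failure of the standard description is bounded by a fixed power of an
explicit element of that ring.

Over fields, the theorems of Steinberg and Borel--Tits recover the
coefficients from a group generated by root subgroups \cite{St,BT73}.
Bunina, Berezovskiy, and Makadiya \cite{BBM} do this for triality groups
over local rings, and also treat homomorphisms which are standard on the
constant root elements modulo the maximal ideal. Twisted and isotropic
groups over general commutative rings are considered in \cite{BM,Gv}.
All these arguments start from a complete family of root subgroups.

For arbitrary subgroups, the model is the theorem of Larsen and Pink
\cite{LP}: a sufficiently general finite subgroup of a simple algebraic
group is a possibly twisted Chevalley group over a finite field.
Pink \cite{P98} described compact subgroups over local fields and their
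isomorphisms. The strong approximation theorems \cite{W,N,P00} concern
congruence closures of finitely generated groups. Over rings of higher
dimension, the published results known to us either concern type $A_1$
\cite{P93,Be,CLM} or require the group to be large modulo the maximal
ideals in question \cite{W,AB}. Here nothing is assumed about the residual
group, nilpotent elements are allowed, and the bound is uniform in the
ring and the subgroup.

\subsection{The groups and the classification}

Put $\Z'=\Z[1/6]$. All coefficient rings are commutative $\Z'$-algebras.
Let $\bG$ be a split adjoint group scheme with irreducible root system,
let $\fg$ be its Lie algebra, and put $d=\dim\bG$ and $n=d^2$.
We embed $\bG$ in $\SL_d$ by the adjoint representation.

Let $R$ be a profinite ring, possibly finite, and let $\Gamma\leq\bG(R)$
be closed. The \emph{trace ring} $A\subseteq R$ is the closed subring
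generated by the traces of elements of $\Gamma$. The \emph{trace algebra}
$\cM\subseteq M_d(R)$ is the closed $A$-span of $\Gamma$.
For a closed ideal $I$ of $A$, put
\[
 G(I)=\bG(R)\cap(1+I\cM).
\]
Section~\ref{sec:finite} fixes a positive integer $e$ depending only on
$\bG$. A \emph{discriminant} of $\Gamma$ is an element
\begin{equation}\label{eq:c}
 c=\det\bigl(\tr(g_ig_j)\bigr)_{1\leq i,j\leq n}\cdot
   \tr\bigl((g^e-1)h\bigr),\qquad g_1,\ldots,g_n,g,h\in\Gamma.
\end{equation}
Over a field, a group has a nonzero discriminant exactly when it is
absolutely irreducible on $\fg$ and its exponent does not divide $e$.

\begin{maintheorem}\label{thm:A}
There is an integer $N$, depending only on $\bG$, such that
\[
 [G(c^NA),G(c^NA)]\leq\Gamma\leq G(A)
\]
for every profinite ring $R$, every closed subgroup $\Gamma\leq\bG(R)$,
and every discriminant $c$ of $\Gamma$.
If $c$ is not a zero divisor in $R$, then also $G(c^N\Jac(A))\leq\Gamma$.
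\end{maintheorem}

We impose no locality, reducedness, or finiteness condition on $R$, and
$\Gamma$ need not be topologically finitely generated.

\subsection{Relative rigidity and the proof}

The relative theorem requires neither root elements in the source nor a
normalization of the residual map.

\begin{maintheorem}\label{thm:B}
There is an integer $N$, depending only on $\bG$, with the following
property. Let $R,R'$ be profinite rings, let $\Gamma\leq\bG(R)$ be closed,
and let $\Psi:\Gamma\to\bG(R')$ be a continuous homomorphism.
For a discriminant $c'$ of $\Psi(\Gamma)$, put $\bar R=R'/\Ann(c'^N)$.
Then there is a unique continuous ring homomorphism $\eta:A\to\bar R$ with
\[
 \eta(\tr g)=\tr\Psi(g)\qquad(g\in\Gamma),
\]
and the reduction of $\Psi$ extends to an $\eta$-semilinear algebra
homomorphism $\cM\to M_d(\bar R)$.
\end{maintheorem}

In particular, suppose that two closed subgroups each have a discriminant
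which is not a zero divisor. Then every topological isomorphism between
them is the restriction of a semilinear isomorphism of their trace algebras.

For the global statement, let $K$ be a field of characteristic different
from $2,3$ over which $\fg$ is irreducible. This excludes only type
$A_\ell$ in characteristics dividing $\ell+1$.
Let $\Gamma\leq\bG(K)$ be finitely generated and Zariski dense.
Let $A$ now be the $\Z'$-algebra generated by the coefficients of the
characteristic polynomials of its elements, and put $E=\Frac A$ and
$\cM=A\Gamma$. The Zariski closure of $\Gamma$ in $\cM\otimes_AE$ is an
$E$-form $\bG_E$ of $\bG$. For $a\in A$ and a maximal ideal $\fm$, put
\[
 G_\fm(a)=(1+a\hM_\fm)\cap\bG_E(\widehat A_\fm\otimes_AE).
\]

\begin{maintheorem}\label{thm:C}
There is a nonzero $a\in A$ such that the closure of $\Gamma$ in
$\prod_\fm\hM_\fm^\times$ contains
\[
 \prod_{\fm\not\ni a}[G_\fm(1),G_\fm(1)]\times\prod_{\fm\ni a}G_\fm(a).
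\]
\end{maintheorem}

The projection to the first factor is Weisfeiler's theorem \cite{W}, and
for $\dim A=1$ the statement is contained in \cite{P00}.
For $\dim A\geq2$, Weisfeiler's theorem omits a whole hypersurface of
maximal ideals. Theorem~\ref{thm:C} covers these as well, with a single
level $a$.

The exponents $N$ are not effective in our proof. Profiniteness is used
throughout, so the classification of \cite{BBM} over arbitrary local rings
is not a special case; see Example~\ref{ex:triality}.

There are three steps. First, suppose that a group contains elements
congruent to $1$ modulo a high power of $c$. The group ring acts on their
linear terms through an order, and successive approximation gives a
congruence subgroup. This use of the adjoint action follows Pink
\cite{P98}; the conductor of the order comes from the theory of polynomial
identities.

Second, such elements must be produced. In dimension one this is automatic,
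since $A/(c)$ is finite. In general we show that all abelian normal sections
of the group modulo $c$ are killed by a bounded power of an explicit ideal
of the group ring. The proof is an induction on the dimension of the
algebraic group and on closed subsets of the spectrum.

Third, that ideal contains an element acting on $\fg$ as a power of $c$.
Testing along valuations and applying Huneke's uniform Brian\c{c}on--Skoda
theorem, we find the required elements in the group generated by a generic
tuple. They specialize to every finite ring, which gives the uniformity.

Sections~\ref{sec:trace} and~\ref{sec:finite} collect the facts on trace
algebras and finite groups. Sections~\ref{sec:charts},
\ref{sec:sections}, and~\ref{sec:generic} carry out the three steps.
Section~\ref{sec:main} proves Theorems~\ref{thm:A} and~\ref{thm:B}, and
Section~\ref{sec:global} contains Theorem~\ref{thm:C} and examples.

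\section{Trace algebras and arcs}\label{sec:trace}

We compare the linear span of a group with its trace algebra, and test
ideal membership by valuations. Throughout, $F$ is a free group of finite
rank, $\widehat F$ is its profinite completion, and
$[g,h]=ghg^{-1}h^{-1}$. For a finitely generated $\Z'$-algebra $A$, write
$\widehat A=\prod_\fm\widehat A_\fm$. Completion is exact on finite
$A$-modules.

\subsection{The conductor}\label{subsec:conductor}

Let $F\to\GL_m(K)$ be absolutely irreducible, where $K$ is a field.
Let $\Lambda$ be the $\Z'$-span of its image, let $A$ be the $\Z'$-algebra
generated by the coefficients of the characteristic polynomials, and put
$\cM=A\Lambda$. The algebra $A$ is finitely generated \cite{Do}, and it
contains the determinants of all elements of $\Lambda$ \cite{Am}.
For $g_1,\ldots,g_{m^2}\in F$ and $\Delta=\det(\tr(g_ig_j))$, Cramer's rule
gives
\begin{equation}\label{eq:cramer}
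 \Delta X=\sum_i\tr(Xg_i)g_i^*,\qquad g_i^*\in\cM,
\end{equation}
for every matrix $X$. Choose the $g_i$ with $\Delta\ne0$.
Then $\cM$ is finite over $A$, and $\cM[1/\Delta]$ is an Azumaya algebra
with basis $(g_i)$.

Let $\Lambda^\sharp$ be the additive span of the values on $\Lambda$ of the
Capelli polynomial
\[
 \operatorname{Cap}_{m^2}=\sum_\pi\operatorname{sgn}(\pi)\,
 y_0x_{\pi(1)}y_1\cdots x_{\pi(m^2)}y_{m^2}.
\]
It is an ideal of $\Lambda$. This polynomial vanishes on smaller matrices,
but not on $m\times m$ matrices over a field. An alternating multilinear
function of $m^2$ such matrices is a multiple of their determinant.
Hence, if a linear operator $L$ on matrices preserves $\Lambda$, then the
coefficients of its characteristic polynomial multiply $\Lambda^\sharp$ into
itself. This is the Razmyslov--Zubrilin identity. For $L(X)=xXy$ it gives
\begin{equation}\label{eq:razmyslov}
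 \tr(x)\tr(y)\Lambda^\sharp\subseteq\Lambda^\sharp\qquad(x,y\in\Lambda).
\end{equation}
Both \eqref{eq:cramer} and \eqref{eq:razmyslov} hold for matrix groups over
any commutative ring.

\begin{lemma}[Conductor]\label{lem:conductor}
Let $\fp\not\ni\Delta$ be a prime of $A$, with residue field $\kappa(\fp)$.
If an ideal $\fa$ of $\Lambda$ has nonzero image in
$\cM\otimes\kappa(\fp)$, then $a\cM\subseteq\fa$ for some
$a\in A\setminus\fp$.
\end{lemma}

\begin{proof}
Put $A^\sharp=\{a\in A:a\Lambda^\sharp\subseteq\Lambda^\sharp\}$.
Taking $L(X)=gX$ shows that the eigenvalues of $g\in F$ are integral over
$A^\sharp$. Thus $A$ is finite over $A^\sharp$.

A multilinear central polynomial has a value on $\Lambda$ which is nonzero
at $\fp$. Its determinant is a scalar $z\in(A\cap\Lambda)\setminus\fp$.
By the Artin--Procesi theorem \cite[13.7.14]{MR}, the ring $\Lambda[1/z]$ is
Azumaya of degree $m$, so its center contains $A$.
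Since $A\cap\Lambda\subseteq A^\sharp$, we get $z^tA\subseteq A^\sharp$ for
some $t$. Now $\fa\cdot z^tA\Lambda^\sharp$ is an ideal of $\cM$ contained in
$\fa$. It is nonzero in the simple algebra $\cM\otimes\kappa(\fp)$, so it
generates $\cM_\fp$ and meets $A\setminus\fp$.
\end{proof}

\subsection{Arcs}

An \emph{arc} of $A$ is a homomorphism $\varphi:A\to\cO$ to the ring of
integers of a nonarchimedean local field. It extends to $\widehat A$.
Let $A$ be an infinite finitely generated domain, and let $0\ne b\in A$.
Every maximal ideal is the center of an arc with $\varphi(b)\ne0$:
choose a curve through it on which $b\ne0$, normalize, and complete.

We use the following theorem of Huneke \cite[Theorem~4.13]{Hu}.
For a reduced finitely generated ring there is an integer $\kappa$ such
that, for every ideal $J$ and every $t\geq0$, the integral closure of
$J^{t+\kappa}$ lies in $J^t$.

\begin{lemma}[Arc test]\label{lem:arc}
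Let $A,b,\kappa$ be as above, let $J$ be an ideal of $A$, and let
$x\in\widehat A$. If $\varphi(x)\in\varphi(J)^{t+\kappa}\cO$ for every arc
with $\varphi(b)\ne0$, then $x\in J^t\widehat A$.
\end{lemma}

\begin{proof}
We may enlarge $J$ by an arbitrarily small ideal of finite index and then
assume $0\ne x\in A$. It suffices to show that $x$ is integral over
$J'=J^{t+\kappa}$. Otherwise $J'/x$ lies in a maximal ideal of $A[J'/x]$.
An arc centered there, with $\varphi(bx)\ne0$, contradicts the hypothesis.
\end{proof}

\subsection{Dense representations}\label{subsec:dense}

Let $\bH$ be a split adjoint simple group with Lie algebra $\fh$, and let
$r$ be the rank of $F$. Put $B_\bH=\Z'[\bH^r]$, so that ring maps
$B_\bH\to R$ correspond to homomorphisms $F\to\bH(R)$.
Let $A_\bH\subseteq B_\bH$ be generated by the coefficients of the
characteristic polynomials of elements of $F$ on $\fh$.

Suppose that $F\to\bH(K)$ has Zariski-dense image. As
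$\operatorname{char}K\ne2,3$, the module $\fh_K$ has just one nontrivial
composition factor $W$, the image of the Lie algebra of the simply
connected cover. Moreover, $\fh_K$ has no nonzero fixed vector, $[W,W]=W$,
and $\bH_K\to\GL(W)$ is a closed immersion; see \cite[\S1]{P98}.
Apply Section~\ref{subsec:conductor} to $W$. The resulting ring $A$ is an
infinite quotient $A_\bH/\fp$. With $E=\Frac A$, the Zariski closure $\bH_E$
of $F$ in $\cM\otimes E$ is an $E$-form of $\bH$.

The \emph{level} of a subset of $\widehat F$ is the ideal of $\widehat A$
generated by the elements $\tr((\gamma-1)g)$, where $\gamma$ runs through
the subset and $g\in F$. These traces are the same on $W$ and on $\fh$.

\begin{lemma}[Lifting of arcs]\label{lem:lift}
\leavevmode
\begin{enumerate}
\item There is a nonzero $b\in A$ such that every arc $\varphi:A\to\cO$ with
$\varphi(b)\ne0$ is induced by a homomorphism $F\to\bH(\cO')$, for a finite
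extension $\cO'$ of $\cO$. Every maximal ideal of $A$ is induced by a
homomorphism $F\to\bH(\overline{\mathbb F}_p)$.
\item Let $c\in A_\bH$. If $\gamma\in\widehat F$ is trivial over every
finite quotient of $B_\bH/(\fp,c^{t+\kappa})$, then its level lies in
$c^t\widehat A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For suitable $b$, the group $\bH_E$ extends to an adjoint semisimple closed
subgroup scheme of $\cM[1/b]^\times$ containing the image of $F$.
Specialization by $\varphi$ gives a representation in a form of $\bH$ over
$\Frac\cO$. Its image is bounded, because it lies in $\cM\otimes\cO$.
After a finite extension, the form splits and the image fixes the
barycenter of a facet of the building. After a further ramified extension
this point is conjugate to the standard hyperspecial vertex; compare
\cite[Lemma~2.4]{La}. This proves the first assertion, and reduction modulo
the maximal ideal of $\cO'$ gives the second.

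In (2), the element $\gamma$ is trivial modulo $\varphi(c)^{t+\kappa}$ in each
of these representations. Apply Lemma~\ref{lem:arc}.
\end{proof}

\section{Finite groups over fields}\label{sec:finite}

We fix the integer $e$ and describe the residual groups with a nonzero
discriminant. In this section $k$ is algebraically closed, of characteristic
$p\ne2,3$.

Call a finite group $\Gamma\leq\bH(k)$ \emph{full} if
$S\leq\Gamma\leq\bH^\sigma$, where $\sigma$ is the Frobenius map of an
$\mathbb F_q$-structure on $\bH_k$ and $S=[\bH^\sigma,\bH^\sigma]$.
The \emph{socle} $S$ is simple, with trivial centralizer in $\bH(k)$.
We use two theorems of Larsen and Pink
\cite[Theorems~0.2, 0.5, and~0.6]{LP}.
\begin{enumerate}
\item[(LP1)] There is $J=J(d)$ such that every finite $\Gamma\leq\GL_d(k)$
has normal subgroups $\Gamma_3\leq\Gamma_2\leq\Gamma_1$ with the following
properties: $[\Gamma:\Gamma_1]\leq J$; the group $\Gamma_1/\Gamma_2$ is a
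product of simple groups of Lie type in characteristic $p$; the group
$\Gamma_2/\Gamma_3$ is abelian of order prime to $p$; and $\Gamma_3$ is a
$p$-group.
\item[(LP2)] There is a representation $V$ of $\bH$ over $\Z$ such that every
finite subgroup of $\bH(k)$ is full or stabilizes a subspace of $V_k$ which
is not $\bH$-stable.
\end{enumerate}
The stabilizers in (LP2) form a family of finite type, so their numbers of
components are bounded. Put $e_0=d!\,J!$.

\begin{lemma}[Large groups]\label{lem:large}
There is $q_0$ such that every full subgroup $\Gamma\leq\bG(k)$ with
$q\geq q_0$ has the following properties.
\begin{enumerate}
\item The exponent of $S$ does not divide $e_0$. A polynomial of degree at
most two on $M_d$ which vanishes on $S$ vanishes on $\bG$.
\item Fewer than $|\Gamma|/(2d^2)$ elements have order divisible by $p$.
\item If a finite subgroup $\Gamma'\leq\bG(k')$ maps onto $\Gamma$, then
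$k'$ has characteristic $p$, and the map transforms characteristic
polynomials by an automorphism of $\overline{\mathbb F}_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
A proper closed subvariety of $\bG$ of bounded degree contains $O(q^{d-1})$
points of $\bG^\sigma$, whereas $|S|$ is at least a constant multiple of
$q^d$. This gives (1) and (2).

By (LP2) and induction on the dimension, a nonabelian composition factor of
a finite subgroup which is not full either has bounded order or is the socle
of a full subgroup in a simple group of smaller dimension.
For large $q$, the group $S$ determines $q$ and the type
\cite[Theorem~37]{St}. Hence $\Gamma'$ in (3) is full, and its socle maps
isomorphically onto $S$. This isomorphism is composed of a field
automorphism and an algebraic automorphism \cite[Theorems~30 and~36]{St}.
The same composite gives the map on $\Gamma'$, since $S$ has trivial
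centralizer.
\end{proof}

We call these full subgroups \emph{large}.

\begin{lemma}[Choice of the exponent]\label{lem:e}
One can choose $e$ so that every subgroup of $\bG(k)$ with a nonzero
discriminant is Zariski dense or large.
\end{lemma}

\begin{proof}
The subgroup is irreducible on $\fg_k$. Every smooth proper closed subgroup
containing it therefore has zero Lie algebra and is finite.
If it is neither dense nor large, (LP2) bounds its order.
Take $e$ divisible by all orders up to this bound.
\end{proof}

\begin{lemma}[Infinitesimal lifts]\label{lem:nolift}
Let $\Gamma$ be large, and let $A$ be a finite local ring whose maximal
ideal has length one. The traces of a homomorphism $\Gamma\to\GL_d(A)$
lifting the adjoint representation do not generate $A$.
\end{lemma}

\begin{proof}
Suppose first that $p=0$ in $A$, so that $A=k_0[\varepsilon]$.
The $\varepsilon$-part $f$ of the trace vanishes on elements of order prime
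to $p$. The translates of $f$ span a space of dimension at most $2d^2$.
If $f\ne0$, the supports of a basis chosen among these translates cover
$\Gamma$, contrary to Lemma~\ref{lem:large}(2). So all traces lie in $k_0$.

If $p$ generates the maximal ideal, there is no such homomorphism.
Indeed, a nontrivial long root element would map to $1+X$, where $X\ne0$
modulo $p$ and $X^3=pY$. The matrices $X,Y$ commute modulo $p$.
Since $p\geq5$, we have $(1+X)^p-1=pX(1+XZ)$ for a polynomial $Z$ in $X,Y$.
The last factor is invertible, so $(1+X)^p\ne1$.
\end{proof}

\section{Charts and approximation}\label{sec:charts}

We show that a normal subgroup of sufficiently small level contains
elements with prescribed linear terms. Retain the notation of
Section~\ref{subsec:dense}, and write $X_\gamma=\gamma-1$.
A subscript $c$ denotes localization.

\subsection{Charts}

A \emph{remainder} is a polynomial map $\cM_c\to\cM_c$ over $A_c$ with no
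terms of degree less than two.

\begin{definition}[Chart]
A \emph{chart} consists of a nonzero $c\in A$ for which $\cM_c$ is Azumaya,
nonzero direct summands $\fw\subseteq\fl$ of $\cM_c$ stable under
conjugation by $F$, and a projection $\pr:\cM_c\to\fl$, such that:
\begin{enumerate}
\item[(C1)] $X_\gamma=\pr X_\gamma+Q(X_\gamma)$ for all $\gamma\in F$, where
$Q$ is a remainder;
\item[(C2)] the image of $\Z'[F]$ in $\End(\fl)$ contains an $A$-submodule
$L$ with $L_c=\Hom(\fl,\fw)$;
\item[(C3)] $[\fw,\fw]=\fw$.
\end{enumerate}
\end{definition}

\begin{lemma}[Existence]\label{lem:chart}
There are a chart with $\fl\otimes E=\operatorname{Lie}\bH_E$ and a finite
generating set $\Sigma$ of $F$ satisfying the further condition:
\begin{enumerate}
\item[(C4)] for each $s\in\Sigma$ there are a linear map $p_s:\cM_c\to\fw$
and a remainder $Q_s$ such that $X=(1-\Ad s)p_s(X)+Q_s(X)$ whenever
$X=X_{[\gamma,s]}$, $\gamma\in F$.
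\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to construct the data over $E$ and then invert a suitable $c$.
Take $\fl=\operatorname{Lie}\bH_E$, and let $\fw$ be its submodule
corresponding to $W$. Then (C3) holds. A linear form vanishing on a tangent
space is the linear part of an equation, which gives (C1).

The augmentation ideal maps $\fl$ into $\fw$, and its elements have no
common kernel. By Lemma~\ref{lem:conductor}, the group ring induces on $\fw$
all elements of an $A$-lattice in $\End(\fw)$. Composing these two families
of maps gives (C2).

By density, every element of $F$ is a product of two semisimple elements,
so we can choose $\Sigma$ to consist of semisimple elements.
The closed variety $\{[g,s]:g\in\bH_E\}$ then has tangent space
$(1-\Ad s)\fl=(1-\Ad s)^2\fl=(1-\Ad s)\fw$ at $1$. This gives (C4).
\end{proof}

\subsection{Approximation}

Fix a chart. Let $\cA$ be the completion of $A$ at a finite set of maximal
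ideals. It is Noetherian, and $c$ is not a zero divisor in it.
In this subsection put $\hM=\cM\otimes\cA$ and
$\fw_0=(\fw\cap\cM)\otimes\cA$, let $\Pi$ be the closure of $F$ in
$\hM^\times$, and take levels in $\cA$.
Conditions (C1) and (C4) extend to $\Pi$ by continuity.

The letter $k$ denotes exponents depending only on the chart, and
$X=O(I)$ means $c^kX\in I\hM$. If $\gamma$ has level in $I$, then
$X_\gamma=O(I)$, since the trace form of $\cM_c$ is perfect.
Fix $k_*$ larger than all the finitely many exponents used below; it does
not depend on $\cA$. An ideal is \emph{deep} if it lies in
$c^{k_*}\Jac(\cA)$. A deep factor absorbs any loss $c^{-k}$.
In particular, for deep $\fq$, Nakayama's lemma gives
\begin{equation}\label{eq:nak}
 c^kI\subseteq I'+\fq I\quad\Longrightarrow\quad c^kI\subseteq I'.
\end{equation}

\begin{lemma}[First approximation]\label{lem:first}
Let $D$ be a closed normal subgroup of $\Pi$ with deep level $I$.
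\begin{enumerate}
\item For every $Y\in c^kI\fw_0$ there is $\gamma\in D$ with
$X_\gamma=Y+O(I^2)$.
\item The level $I'$ of $\overline{[D,D]}$ satisfies $c^kI^2\subseteq I'$
and $c^kI'\subseteq I^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $c^{-k}I^2\hM$, the map $\gamma\mapsto X_\gamma$ is a continuous
equivariant homomorphism on $D$, and agrees with
$\gamma\mapsto\pr X_\gamma$ by (C1). Its image is a closed
$\Z'[F]$-submodule, so contains the classes of
$\sum_\gamma\cA L(\pr X_\gamma)$.
By (C1) and \eqref{eq:nak}, the elements $\tr(g\pr X_\gamma)$ generate a
module containing $c^kI$. Thus (C2) gives (1).

For $\gamma,\delta\in D$, the matrix $X_{[\gamma,\delta]}$ equals
$X_\gamma X_\delta-X_\delta X_\gamma+O(I^3)$. This gives the second inclusion
in (2). The first follows from (1), (C3), and \eqref{eq:nak}.
\end{proof}

\begin{lemma}[Iteration]\label{lem:iteration}
Let $\fq$ be deep, and let $D$ be a closed normal subgroup of $\Pi$ with
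level $I\subseteq\fq^4$.
\begin{enumerate}
\item For $j\geq1$ and $Y\in\fq^jI\fw_0$, there is $\gamma\in D$ with
$X_\gamma\equiv Y\pmod{\fq^{j+2}I\hM}$.
\item If $\fl=\fw$, every $Y\in\fq I\fw_0$ equals $\pr X_\gamma$ for some
$\gamma\in D$.
\item Assume \textup{(C4)}. If $x=[\gamma,s]$, with $\gamma\in\Pi$ and
$s\in\Sigma$, satisfies $X_x\in\fq^2I\hM$, then $x\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=1$, assertion (1) follows from Lemma~\ref{lem:first}.
If it holds for $j$, then by \eqref{eq:nak} the level of
$D\cap(1+\fq^jI\hM)$ lies between $c^k\fq^jI$ and $\fq^jI$.
Lemma~\ref{lem:first} for this subgroup approximates every
$Y\in\fq^{j+1}I\fw_0$ with error $O(\fq^{2j}I^2)$.
This error lies in $\fq^{j+3}I\hM$, which proves (1).

For (2), suppose that $\gamma_j\in D\cap(1+\fq I\hM)$ satisfies
$Y-\pr X_{\gamma_j}\in\fq^jI\fw_0$; we start with $\gamma_1=1$.
Approximate this difference by $\delta\in D$ as in (1).
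Then $\gamma_{j+1}=\gamma_j\delta$ satisfies the condition for $j+1$, and the
sequence converges.

For (3), suppose $X_x\in\fq^jI\hM$ with $j\geq2$.
Then $p_s(X_x)\in\fq^{j-1}I\fw_0$. Approximate it by $\delta\in D$ as in (1),
and put
\[
 x'=[\delta^{-1}\gamma,s]=\delta^{-1}x\,s\delta s^{-1}\in xD.
\]
Condition (C4) gives $X_{x'}\in\fq^{j+1}I\hM$. Repeating this, we find
elements of the closed set $xD$ tending to $1$.
\end{proof}

\begin{proposition}[Deep subgroups]\label{prop:deep}
Assume \textup{(C4)}. Let $\fa$ be an ideal of $\Z[F]$ which kills $\fl$ and
lies in the augmentation ideal. Then $\fa^5$ kills $D/\overline{[D,D]}$ for
every closed normal subgroup $D$ of deep level.
\end{proposition}

\begin{proof}
Let $\fq$ be the level of $D$. By Lemma~\ref{lem:first}(2), the third closed
derived subgroup $D'''$ has a level $I$ with
$\fq^9\subseteq I\subseteq\fq^7$.

Let $\lambda=\sum n_ig_i\in\fa$ and $X_\gamma=O(\fq^t)$. By (C1), the element
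$\gamma'=\prod g_i\gamma^{n_i}g_i^{-1}$ satisfies $X_{\gamma'}=O(\fq^{2t})$.
Thus every element of $\fa^4\cdot(D/\overline{[D,D]})$ has a representative
$\gamma$ with $X_\gamma\in\fq^{15}\hM\subseteq\fq^2I\hM$.
Lemma~\ref{lem:iteration}(3) puts $[\gamma,s]$ in $D'''$ for all
$s\in\Sigma$. So $F$ fixes the class of $\gamma$, and $\fa$ kills it.
\end{proof}

\section{Abelian sections}\label{sec:sections}

We remove the restriction on the level in Proposition~\ref{prop:deep}.

A \emph{section} of a quotient $\Pi$ of $\widehat F$ is an abelian group
$D/D'$, where $D'\leq D$ are closed normal subgroups of $\Pi$.
It is a $\Z[F]$-module. An ideal $\fa$ \emph{controls} $\Pi$, or a layer of a
normal series of $\Pi$, if a single power of $\fa$ kills all sections there.
If $\Pi_1$ is closed and normal, every section is an extension of a section
of $\Pi/\Pi_1$ by a section inside $\Pi_1$. Hence control passes to
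quotients, through finite normal series, and to subdirect products with
finitely many factors.

Put $F^{[0]}=F$, and let $F^{[j+1]}$ be generated by the $e_0$th powers in
$F^{[j]}$. Let $\fc_j$ be the ideal of $\Z[F]$ generated by the values of
$\operatorname{Cap}_n$ on the augmentation ideal of $\Z[F^{[j]}]$.
It kills every module on which $F^{[j]}$ acts trivially, and every matrix
representation of degree less than $d$ over a commutative ring.
In this section $\dim\bH\leq d$.

\begin{lemma}[Residual groups]\label{lem:residual}
Let $\Pi$ be the image of $F$ in a finite product $\prod\bH(k_i)$, where the
$k_i$ are finite fields. If $\fa\subseteq\fc_1$ kills every $\fh_{k_i}$, then
$\fa^{d+2}$ kills all sections of $\Pi$.
\end{lemma}

\begin{proof}
Over $\bar k_i$, choose a parabolic subgroup minimal among those containing
the $i$th image. Its unipotent radical has a normal series of length at most
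$d$ whose layers are subquotients of the module $\fh$.
By minimality and \cite{BT71}, the image in the Levi quotient has no
nontrivial normal unipotent subgroup. So (LP1) applies to it with
$\Gamma_3=1$. The group $F^{[1]}$ maps into $\Gamma_1$. It centralizes
$\Gamma_2$, because $F$ permutes the at most $d$ weights of this abelian
group.

Take the product of these series over all $i$ and intersect it with $\Pi$.
The layer coming from the groups $\Gamma_1/\Gamma_2$ is a subdirect product
of nonabelian simple groups, so has no nontrivial sections.
The ideal $\fa$ kills the sections in each of the remaining $d+2$ layers.
\end{proof}

For a finitely generated $B_\bH$-algebra $B$, let $\Pi(B)$ be the closure of
$F$ in $\bH(\widehat B)$.

\begin{theorem}[Sections]\label{thm:sections}
For every ideal $I$ of $A_\bH$, the group $\Pi(B_\bH/IB_\bH)$ is controlled
by
\[
 \fa=\fc_{\dim\bH}\cap\Ann_{\Z[F]}(\fh\otimes B_\bH/IB_\bH).
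\]
\end{theorem}

\begin{proof}
We use induction on $\dim\bH$, for all ranks of $F$ at once, and Noetherian
induction on $I$. Sections are detected in finite quotients. We may
therefore complete at finite sets of maximal ideals, provided the exponents
do not depend on these sets.

The powers of the nilradical of $B_\bH/IB_\bH$ give finitely many congruence
layers, all killed by $\fa$. So it suffices to control $\Pi(B)$, where $B$ is
the quotient by one of the finitely many minimal primes.
Let $K=\Frac B$, and let $\fp\supseteq I$ be the kernel of $A_\bH\to B$.

\smallskip\noindent\emph{The dense case.}
Suppose that $F$ is Zariski dense in $\bH_K$. Choose a chart as in
Lemma~\ref{lem:chart}, and lift its denominator to
$c\in A_\bH\setminus\fp$. After inverting a nonzero element of $B$, the
representation on $W$ is a closed immersion. Since $\widehat B$ is
torsion-free, $\Pi(B)$ is a quotient of the closure $\Pi$ of $F$ in
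$\hM^\times$.

The elements of deep level form a closed normal subgroup of $\Pi$, which is
controlled by Proposition~\ref{prop:deep}. An ideal is deep if it lies in
$c^{k_*+1}\cA$ and in $\Jac(\cA)$. By Lemma~\ref{lem:lift}, an element of
$\widehat F$ therefore has deep level if it is trivial in
$\Pi(B_\bH/(\fp,c^{k_*+1+\kappa}))$ and over all finite residue fields of
$B_\bH/\fp B_\bH$. The first group is controlled by Noetherian induction, and
the product of the residual groups by Lemma~\ref{lem:residual}.
This controls $\Pi$.

\smallskip\noindent\emph{The remaining case.}
Replacing $B$ by its normalization in a finite extension of $K$ does not
change $\Pi(B)$. So we may assume that $B$ is normal and that all groups
below are defined and split over $K$. If the image of $F$ lies in a proper
parabolic subgroup, call that subgroup $\bM$. Otherwise let $\bM\ne\bH$ be
the Zariski closure of the image; then $\bM^\circ$ is reductive by
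\cite{BT71}. Let $\prod\bH_i$ be the adjoint semisimple quotient of
$\bM^\circ$, with simple factors $\bH_i$. These data extend over $B[1/b]$ for
some $b\ne0$, and $\Pi(B)\leq\bM(\widehat B[1/b])$.

Let $F'\trianglelefteq F$ act on $\prod\bH_i$ by inner automorphisms, with
$F/F'$ acting faithfully on the Dynkin diagram. Then $F'$ has finite index
and contains $F^{[1]}$. Let $\Pi'$ be its closure and $\Pi''$ the kernel of
the map from $\Pi'$ to $\prod\bH_i$. We control the four layers of
\[
 \Pi(B)\geq\Pi'\geq\Pi''\geq\Pi''\cap\bM^\circ\geq1.
\]
The group $F^{[1]}$ acts trivially on the first layer.
The third lies in the component group of $\bM$. This is a quotient of the
residual group at a maximal ideal not containing $b$, so
Lemma~\ref{lem:residual} applies.

If $\bM$ is parabolic, the fourth layer lies in the product of its unipotent
radical and the center of a Levi subgroup. This group is filtered by
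subquotients of $\fh$ and a trivial module. Otherwise the fourth layer lies
in the center of $\bM^\circ$. That center has at most $d$ weights on $\fh$,
permuted by $F$, so $F^{[1]}$ centralizes it.

For the second layer, consider the Zariski closure of $F'$ in $\bH_i$.
If $\bM$ is parabolic, this closure can be proper. In that event we refine
the choice of $\bM$ as follows. Take the parabolic subgroup to be minimal,
and let $\bM$ be the inverse image in it of the Zariski closure of $F$ in its
Levi quotient. That closure has reductive identity component by
\cite{BT71}. The first and third layers are treated as above. The fourth is
an extension of a subgroup of the center of this reductive group by a
subgroup of the unipotent radical of the parabolic, and both were treated in
the preceding paragraph. Thus we may assume that $F'\to\bH_i(K)$ is dense
for every $i$.

The nontrivial composition factor $W_i$ of $\operatorname{Lie}\bH_i$ occurs
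in $\operatorname{Lie}\bM\subseteq\fh_K$. The eigenvalues of $F'$ on it are
therefore integral over $B$, so its trace ring lies in $B$.
If $\gamma\in\widehat{F'}$ is trivial in the group $\Pi(B_{\bH_i})$ formed
for $F'$, then Lemma~\ref{lem:lift}(2) with $c=0$ shows that its level is
zero. By \eqref{eq:cramer}, it is trivial in $\bH_i(\widehat B[1/b])$.
Hence $\Pi'/\Pi''$ is a subdirect product of quotients of the groups
$\Pi(B_{\bH_i})$.

Since $\dim\bH_i<\dim\bH\leq d$, induction shows that $\Pi(B_{\bH_i})$ is
controlled by the ideal $\fc_{\dim\bH_i}$ of $\Z[F']$.
This ideal contains the defining generators of $\fc_{\dim\bH}$, because
$F^{[1]}\leq F'$. The set of these generators is stable under conjugation
by $F$. So $\fc_{\dim\bH}$ controls the second layer.
\end{proof}

\section{The generic group}\label{sec:generic}

Let $F$ be free on $g_1,\ldots,g_n,g,h$, and put $B=B_\bG$.
The tautological map $F\to\bG(B)$ is dense over $\Frac B$, with $W=\fg$.
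Write $A_0,\Lambda_0,\cM_0$ for the rings of
Section~\ref{subsec:conductor}, and let $c\in A_0$ be the universal
discriminant \eqref{eq:c}. We construct a chart with this denominator and
then produce elements of deep level.

By Lemmas~\ref{lem:lift} and~\ref{lem:e}, every maximal ideal $\fm\not\ni c$
is induced by a map $F\to\bG(k)$ with large image, irreducible on $\fg_k$.
Since $A_0$ is a Jacobson ring, Lemma~\ref{lem:conductor} gives:
\begin{equation}\label{eq:null}
 \text{an ideal of $\Lambda_0$ which is nonzero at every $\fm\not\ni c$
 contains some $c^t\cM_0$.}
\end{equation}

\subsection{The universal chart}

\begin{lemma}\label{lem:universal}
There is a chart with denominator $c$ such that $\fw=\fl$ and
$\fl\otimes B_c=\ad(\fg\otimes B_c)$. Its remainder $Q$ is quadratic, and
\textup{(C1)} holds for all points of $\bG$ over $B_c$-algebras.
\end{lemma}

\begin{proof}
Write $A_c=A_0[1/c]$ and $\cM_c=\cM_0[1/c]$, so that
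$\cM_c\otimes B_c=M_d(B_c)$. Transposition for the Killing form sends
$\gamma$ to $\gamma^{-1}$, so it induces an involution of $\cM_c$.
Let $\cM_c^-$ be the summand of skew elements. Let $\fl\subseteq\cM_c^-$
consist of the elements killed, under the conjugation action, by the kernel
of $A_c[F]\to\cM_c$.

At a closed point, Lemma~\ref{lem:large}(1) identifies $\cM_c^-$ with
$\bigwedge^2\fg_k$. It also shows that the linear equations defining $\fl$
have a solution space of dimension
$d\cdot\dim\Hom_\bG(\fg_k,\bigwedge^2\fg_k)$.
The module $\fg_k$ is an irreducible Weyl module. Thus it and
$\bigwedge^2\fg_k$ are tilting, and this Hom space has the same dimension as
in characteristic zero, namely one \cite[II.4.13, II.4.21]{Ja}.
The equations have constant rank over the reduced ring $A_c$.
Hence $\fl$ is a direct summand of rank $d$, compatible with base change.

Over $B_c$ it contains $\ad\fg$, and so equals it. Conjugation therefore
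induces an isomorphism $\cM_c\to\End(\fl)$; write $X*Y$ for this action.
Condition (C2) follows from \eqref{eq:null}, and (C3) holds in every fiber.

For a point $1+X$ of $\bG$ and $Y\in\fl$, we have
$((1+X)*Y)(1+X)=(1+X)Y$, that is,
\[
 X*Y-XY+YX=-(X*Y)X.
\]
In a fiber, the left side vanishes for all $Y$ exactly when $X$ is a
derivation of $\fg_k$, and all such derivations are inner \cite[V.5]{Se}.
So the left side defines a split injection
$\cM_c/\fl\to\Hom(\fl,\cM_c)$. Applying a left inverse gives (C1).
\end{proof}

Put $\fl_0=\fl\cap\cM_0$.

\subsection{An estimate along arcs}

\begin{lemma}\label{lem:estimate}
For every $t$ there is $C$ with the following property.
Let $\cO$ be the ring of integers of a local field, with valuation $v$ and
uniformizer $\pi$. Let $F\to\bG(\cO)$ satisfy $0<v(c)<\infty$.
Suppose that some $\lambda\in\Z[F]$ acts on $\fg_\cO$ as a scalar of
valuation at most $tv(c)$, and kills all sections of the image of $F$ in
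$\bG(\cO/\pi^m)$. Then $m\leq Cv(c)$.
\end{lemma}

\begin{proof}
Suppose that an element of this image has $v(X_\gamma)=w$, where $0<w<m$.
The congruence layer between $w$ and $\min(2w,m)$ is a section on which
$\lambda$ acts by the given scalar. Hence $w\leq tv(c)$ or $w\geq m-tv(c)$.
Let $\Theta$ be the image of $F$ modulo $\pi^{m-tv(c)}$.
If $\Theta$ does not inject modulo $\pi$, its last nontrivial congruence
subgroup is abelian and normal, and contains an element with
$v(X_\gamma)\leq tv(c)$.

Assume that there is a sequence of examples with $m/v(c)\to\infty$.
Let $\cO^*$ be a nonprincipal ultraproduct of their rings, and put
$\bar\cO=\cO^*/\bigcap_jc^j\cO^*$. This is a valuation ring in which $c$ is a
nonzero nonunit, with fraction field $L=\bar\cO[1/c]$.
The ultraproduct of the groups $\Theta$ maps to $\bG(\bar\cO)$; let
$\Theta^*$ be its image. It has the nonzero discriminant $c$.
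It is not a large finite group, since then $c$ would be a root of unity.
By Lemma~\ref{lem:e}, it is Zariski dense in $\bG_L$. In particular, it has
no nontrivial solvable normal subgroup.

By the first paragraph, almost all the groups $\Theta$ inject modulo $\pi$,
and (LP1) applies to them. The number and the ranks of the simple factors
are bounded, since finite $2$-subgroups of $\GL_d$ in odd characteristic
have boundedly many generators. The ultraproduct of the subgroups
$\Theta_2$ is solvable, so maps trivially. That of the subgroups $\Theta_1$
has dense image. Therefore $\Theta^*$ has a dense normal subgroup $S$ which
is an ultraproduct of finite simple groups of one Lie type.

By \cite{Po}, the group $S$ is the elementary subgroup of $\bH(k_0)$, for a
quasi-split adjoint absolutely simple group $\bH$ over an infinite field
$k_0$ of characteristic different from $2,3$.
By the Borel--Tits theorem \cite[Theorem~A]{BT73}, its dense embedding in
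$\bG(L)$ is given by a field embedding $k_0\to L$ and an isomorphism
$\bH_L\simeq\bG_L$. Conjugation by an element of $\Theta^*$ preserves the
dense set $S$ of $k_0$-points, so is defined over $k_0$.
Thus $\Theta^*\leq\bH(k_0)$ and $c\in k_0$.
The long root elements with parameters $c^{-j}$, $j\geq1$, then lie in $S$.
Their entries cannot all belong to $\bar\cO$, a contradiction.
\end{proof}

\subsection{Prescribed linear terms}

\begin{proposition}\label{prop:supply}
There are $N_0$ and $k$ with the following property.
Let $I$ be an ideal of finite index in $A_0$ containing a power of $c$.
For every $j\geq N_0$ and $Y\in\fl_0$, there is $\gamma\in[F,F]$ with
\[
 X_\gamma\equiv c^jY\pmod{c^{2j-k}\cM_0+I\cM_0}.
\]
\end{proposition}

\begin{proof}
At each $\fm\not\ni c$, the image of $F^{[d]}$ contains the socle and is
irreducible, by Lemma~\ref{lem:large}(1). So $\fc_d$ is nonzero there.
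By \eqref{eq:null}, for every large $t$ there is $\lambda\in\fc_d$ acting on
$\fg_B$ as $c^t$ times a power of $6$. Fix such a $t$, large in terms of
$k_*$ and $\kappa$. By Theorem~\ref{thm:sections}, a power of $\lambda$ kills
all sections of $\Pi(B/c^tB)$.

Let $D$ be the kernel of $\widehat F\to\Pi(B/c^tB)$, and let $I_D$ be its
level. Lemma~\ref{lem:lift}(2) gives
$I_D\subseteq c^{t-\kappa}\widehat A_0$. We need a lower bound.
Let $I'\supseteq I$ be the ideal of $A_0$ corresponding to
$I_D+I\widehat A_0$. Take an arc $\varphi$ with $\varphi(bc)\ne0$, where $b$
is as in Lemma~\ref{lem:lift}, and lift it to $F\to\bG(\cO)$.
Put $m=v(\varphi(I'))$. If $v(c)=0$, then $m=0$.
If $m>v(c)>0$, then $D$ is trivial modulo $\pi^{m-v(c)}$ by
\eqref{eq:cramer}. The image of $F$ modulo this ideal is thus a quotient of
$\Pi(B/c^tB)$, and Lemma~\ref{lem:estimate} applies.
In all cases $m\leq(C+1)v(c)$. Lemma~\ref{lem:arc} now gives
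\[
 c^{(C+1)(\kappa+1)}\in I_D+I\widehat A_0,
\]
with an exponent independent of $I$.

Let $\cA$ be the completion at the maximal ideals containing $I$.
Applying the last inclusion to all powers of $I$, we see that $I_D\cA$
contains $c^{(C+1)(\kappa+1)}$. Put $\fq=c^{k_*+1}\cA$.
By Lemma~\ref{lem:first}(2) and the choice of $t$, the level of
$\overline{[D,D]}$ lies in $\fq^4$ and contains a fixed power of $c$.
For $j\geq N_0$, Lemma~\ref{lem:iteration}(2) therefore gives an element of
this group with $\pr X_\gamma=c^jY$. By (C1) and Nakayama's lemma, its level
lies in $c^j\cA$, and so $X_\gamma=c^jY+O(c^{2j})$.
Finally, approximate $\gamma$ by an element of $[F,F]$.
\end{proof}

\section{Subgroup classification and relative rigidity}\label{sec:main}

We specialize the generic group to a finite ring and treat separately the
components where the discriminant is invertible and where it is nilpotent.

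\subsection{Specialization}

Increase $k$ so that the following statements hold. The map $P=c^k\pr$ has
the form $P(X)=\sum\tr(Xb_i)Y_i$, with $b_i\in\cM_0$ and $Y_i\in\fl_0$.
The map $c^kQ$ is a quadratic form in the traces $\tr(Xg_i)$, with
coefficients in $\cM_0$. Finally, by \eqref{eq:null} and (C3),
\begin{equation}\label{eq:k}
 c^k\in\Lambda_0^\sharp,\qquad c^kA_0\subseteq\tr\Lambda_0,\qquad
 c^k\in\tr([\fl_0,\fl_0]\cM_0).
\end{equation}
Since $B[\bG]$ has no $c$-torsion, Lemma~\ref{lem:universal} gives
\begin{equation}\label{eq:chart}
 c^kX=P(X)+(c^kQ)(X)\qquad(1+X\in\bG(R))
\end{equation}
for every $B$-algebra $R$.

Now let $R$ be finite and $\Gamma\leq\bG(R)$. The elements defining a
discriminant of $\Gamma$ give a map $B\to R$. Let $A'\subseteq R$ be generated
by the trace ring $A$ and the image of $A_0$. Put $\cM'=A'\cM$ and
$\fl'=A'\fl_0$, and let $\Lambda$ be the additive span of $\Gamma$.
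We prove the lower bounds for the larger groups
$G'(I)=\bG(R)\cap(1+I\cM')$, where $I$ is an ideal of $A'$.

\begin{lemma}[Uniform conductor]\label{lem:uniform}
One has $c^{3k}\cM'\subseteq\Lambda$.
\end{lemma}

\begin{proof}
The ring $A'$ is spanned by products $a=a_0\tr(h_1)\cdots\tr(h_s)$, with
$a_0\in A_0$ and $h_i\in\Gamma$. By \eqref{eq:k}, either $c^ka$ or $c^{2k}a$
is a product of an even number of traces of elements of $\Lambda$.
By \eqref{eq:razmyslov}, it multiplies $c^k\in\Lambda^\sharp$ into $\Lambda$.
So $c^{3k}a$ is a scalar matrix in $\Lambda$.
\end{proof}

The idempotents of $A'$ decompose $R$ and $\cM'$ into components $R_\fm$ and
$\cM'_\fm$, indexed by the maximal ideals of $A'$.
Call $\fm$ \emph{good} if $c\notin\fm$.

\subsection{The good components}

For good $\fm$, put $G_j=\bG(R_\fm)\cap(1+\fm^j\cM'_\fm)$.

\begin{proposition}\label{prop:good}
The group $\Gamma\cap\bG(R_\fm)$ is nontrivial and contains $G_1$ and
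$[G_0,G_0]$.
\end{proposition}

\begin{proof}
The algebra $\cM'_\fm$ is a matrix algebra over $A'_\fm$, and it is spanned
additively by $\Gamma$, by Lemma~\ref{lem:uniform}.
The residual group $\bar\Gamma\leq G_0/G_1$ is large; let $S$ be its socle.
The group $G_0/G_1$ lies in the additive span of $\bar\Gamma$, hence in
$\bG^\sigma$. So its commutator subgroup is $S$.

By \eqref{eq:chart}, the layer $G_j/G_{j+1}$ embeds in
$(\fm^j/\fm^{j+1})\otimes\fl'$ for $j\geq1$. Let $\Gamma_\fm$ be the
projection of $\Gamma$. The group ring acts on $\fl'_\fm$ through all its
endomorphisms. Thus the image of $\Gamma_\fm\cap G_1$ in the first layer is
$V\otimes\fl'$ for a subspace $V\subseteq\fm/\fm^2$.
If $V$ is proper, divide $A'_\fm$ by the inverse image of a hyperplane
containing $V$. We obtain a lift of $\bar\Gamma$ whose traces generate the
quotient ring, contrary to Lemma~\ref{lem:nolift}.
So the first layer is filled. Since $\fl'_\fm$ is perfect, commutators fill
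all the further layers, and $G_1\leq\Gamma_\fm$.

Let $\fn$ be a maximal ideal of $R$ not lying over $\fm$. The kernel of
$\Gamma\to\bG(R/\fn)$ has nontrivial image in $\bar\Gamma$.
Otherwise Lemma~\ref{lem:large}(3) would give $\fn\cap A'=\fm$, because $A'$
is generated by coefficients of characteristic polynomials.
This image therefore contains $S$. As $S$ is perfect, the same holds for the
intersection of all these kernels and for its derived series.
That series ends inside $D=\Gamma\cap\bG(R_\fm)$.
So the image of $D$ in $\bar\Gamma$ contains $S$.
The subgroup $[D,G_1]\leq D$ then fills the first layer, and $G_1\leq D$ as
before. This proves all the assertions.
\end{proof}

\subsection{The remaining components}

Let $R_b$ be the product of the components on which $c$ is nilpotent, and
let $\Gamma_b$ be the projection of $\Gamma$ to $\bG(R_b)$.
By Proposition~\ref{prop:good}, the good components of an element of
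$[\Gamma,\Gamma]$ belong to $\Gamma$. Hence
\begin{equation}\label{eq:split}
 [\Gamma_b,\Gamma_b]\times1\leq\Gamma.
\end{equation}
Put $N_1=\max(N_0+3k,\,8k+1)$.

\begin{proposition}\label{prop:bad}
Every $x\in\bG(R_b)\cap(1+c^{N_1+k}\cM')$ has a factorization
\[
 x=\gamma z,\qquad \gamma\in[\Gamma_b,\Gamma_b],\qquad
 X_\gamma,X_z\in c^{N_1}\cM',\qquad c^kX_z=0.
\]
\end{proposition}

\begin{proof}
We work over $R_b$. First, for $j\geq N_1$ and $Y\in\fl'$ there is
$\delta\in[\Gamma_b,\Gamma_b]$ with
\begin{equation}\label{eq:delta}
 X_\delta\equiv c^jY\pmod{c^{j+k+1}\cM'}.
\end{equation}
It suffices to take $Y=aY_0$, with $a\in A'$ and $Y_0\in\fl_0$.
Proposition~\ref{prop:supply} gives $\delta_0$ with
$X_{\delta_0}\equiv c^{j-3k}Y_0$ modulo $c^{2j-7k}\cM'$.
By Lemma~\ref{lem:uniform}, the scalar matrix $c^{3k}a$ equals $\sum n_ih_i$
with $n_i\in\Z$ and $h_i\in\Gamma_b$. Since $Y_0\in\ad\fg$, we have
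$\sum n_ih_iY_0h_i^{-1}=c^{3k}aY_0$.
Thus $\delta=\prod h_i\delta_0^{n_i}h_i^{-1}$ satisfies \eqref{eq:delta}.

Suppose that $X_z\in c^{N_1}\cM'$ and $P(X_z)=c^{j+k}Y$, with $Y\in\fl'$.
This holds for $z=x$ and $j=N_1$. Choose $\delta$ by \eqref{eq:delta}.
Since $P(Y)=c^kY$, the element $\delta^{-1}z$ satisfies the same conditions
with $j+1$ in place of $j$. As $c$ is nilpotent, we reach $P(X_z)=0$.

The ideal $I=\tr(X_z\cM')$ lies in $c^{N_1}A'$, and \eqref{eq:chart} gives
$c^kX_z\in I^2\cM'$. Hence $c^kI\subseteq I^2\subseteq c^{N_1}I$.
Nakayama's lemma gives $c^kI=0$, so $I^2=0$ and $c^kX_z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $N=N_1+k$, and first let $R$ be finite. The factors $z$ in
Proposition~\ref{prop:bad} commute with all elements of $1+c^k\cM'$, so
$[\gamma z,\gamma'z']=[\gamma,\gamma']$. Together with \eqref{eq:split} and
Proposition~\ref{prop:good}, this gives
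\begin{equation}\label{eq:main}
 [G'(c^NA'),G'(c^NA')]\leq\Gamma.
\end{equation}
The same results show that for every $x\in G'(c^N\Jac(A'))$ there is
$\gamma\in\Gamma$ with $c^k(x-\gamma)=0$.

For profinite $R$, apply these statements to all finite quotients.
By compactness of $\Gamma$, they hold over $R$ for the groups $G(c^NA)$ and
$G(c^N\Jac(A))$. If $c$ is not a zero divisor, then $x=\gamma$.
The inclusion $\Gamma\leq G(A)$ is immediate.
\end{proof}

\subsection{Relative rigidity}

As in \cite{P98}, we apply the subgroup theorem to the graph of the
homomorphism. We first construct elements of the groups $G'(I)$.

Let $Y\in\fl_0$. The map $x\mapsto\pr(x-1)$ is \'etale at the identity of
$\bG$ over $B_c$. So there is a unique $x_Y(T)\in\bG(B_c[[T]])$ with
$x_Y(0)=1$ and $\pr(x_Y(T)-1)=c^kTY$. Writing $x_Y(T)=1+c^kX$, we obtain
$X=TY+(c^kQ)(X)$ from (C1). Hence
\begin{equation}\label{eq:series}
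 x_Y(T)\in1+c^k\bigl(TY+T^2\cM_0[[T]]\bigr).
\end{equation}
This series has coefficients in $M_d(B)$. For finite $R$ and nilpotent
$a\in A'$, it gives an element $x_Y(a)\in G'(aA')$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $R,R'$ be finite. Apply the preceding notation to the graph
$\widetilde\Gamma\leq\bG(R\times R')$ and to a discriminant $c$ with second
coordinate $c'$. Let $I$ be the kernel of the first projection $A'\to R$.
Since $\widetilde\Gamma$ is a graph, $\widetilde\Gamma\cap G'(I)=1$.
We claim that $c^{2s+3k}I=0$, where $s=N_1+k$.

At a good $\fm$, Proposition~\ref{prop:good} first shows that $I_\fm$ is a
proper ideal, and then that $G'(I_\fm)=1$.
By \eqref{eq:series}, every $a\in I_\fm$ lies in $a^2A'$, so is zero.

Let $a\in I$ be supported on the remaining components, and work on these.
The commutator of $x_Y(c^sa)$ and $x_{Y'}(c^s)$ lies in $G'(I)$, and it lies
in $\widetilde\Gamma$ by \eqref{eq:main}. So these elements commute, and
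\eqref{eq:series} gives
\[
 c^{2s+2k}a\,(YY'-Y'Y)\in c^{3s+2k}a\cM'\qquad(Y,Y'\in\fl_0).
\]
By \eqref{eq:k}, we have $c^{2s+3k}a\in c^{3s+2k}aA'$.
Since $s>k$ and $c$ is nilpotent here, the claim follows.

Thus every polynomial relation among the traces of $\Gamma$ holds among the
traces of $\Psi(\Gamma)$ after multiplication by $c'^{2s+3k}$.
This defines $\eta$. Suppose that an element of $\cM'$ has coordinates
$(0,X)$. Then $(0,\tr(X\Psi(g)))\in I$ for every $g\in\Gamma$, and
\eqref{eq:cramer} gives $c'^{2s+3k+1}X=0$.
This defines the algebra homomorphism, with $N=2s+3k+1$.
Uniqueness holds because the traces generate $A$.

In the profinite case, the reduction of $\Psi$ to a finite quotient of $R'$
factors through a finite quotient of $R$. The maps just constructed are
compatible, and their inverse limits are the required maps.
\end{proof}

\section{Strong approximation and examples}\label{sec:global}

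We embed the congruence closure of a finitely generated group in a split
group over a profinite ring, and then illustrate the role of the
discriminant.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Write $\Gamma$ as a quotient of $F$. We are in the setting of
Section~\ref{subsec:dense}, with $W=\fg_K$. Choose a nonzero discriminant
$c$, and choose $b$ as in Lemma~\ref{lem:lift}, divisible by $c$.
Let $R$ be the product of the rings $\cO'$ over all arcs with
$\varphi(b)\ne0$, taken up to isomorphism. Then $c$ is not a zero divisor
in $R$.

The proof of Lemma~\ref{lem:lift} gives a continuous algebra map
$\hM\to M_d(R)$ which takes $\Gamma$ and all the groups $G_\fm(1)$ into
$\bG(R)$. Lemma~\ref{lem:arc} with $J=0$ shows that $\widehat A\to R$ is
injective. By \eqref{eq:cramer}, so is $\hM\to M_d(R)$.
The closure of $\Gamma$ in $\hM^\times$ is therefore identified with its
closure in $\bG(R)$.

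By Lemma~\ref{lem:conductor}, there is $t$ such that $c^t\hM$ lies in the
closed additive span of $\Gamma$, and $c^t\widehat A$ lies in its closed
trace ring. Put $a=c^{N+2t}$. If $c\notin\fm$, then $G_\fm(1)$ lies in the
congruence subgroup of level $c^N$ in Theorem~\ref{thm:A}, and the first
assertion of that theorem applies. If $c\in\fm$, the $\fm$-component of $c^t$
lies in the Jacobson radical of the closed trace ring. The second assertion
then applies to $G_\fm(a)$. A closed subgroup containing all these factors
contains their product.
\end{proof}

\begin{example}[The second factor of the discriminant]
Let $p\equiv\pm1\pmod5$. The icosahedral subgroup of
$\operatorname{PGL}_2(\mathbb F_p)$ has order prime to $p$, so it lifts to
$\operatorname{PGL}_2(\Z_p)$. It is absolutely irreducible on $\fg$ modulo
$p$, so the determinant in \eqref{eq:c} can be chosen to be a unit.
Its trace ring is $\Z_p$, but the group is finite.
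Thus the factor $\tr((g^e-1)h)$ cannot be omitted.
\end{example}

\begin{example}[Triality groups]\label{ex:triality}
Let $\bG$ have type $D_4$, with triality automorphism $\tau$, and let $\rho$
be a continuous automorphism of a profinite ring $R$ with $\rho^3=1$.
The triality group $\bG(R)^{\tau\rho}$ of \cite{BBM} is closed in $\bG(R)$,
and its adjoint traces lie in $R^\rho$.
Let $\Gamma$ be any closed subgroup of it having a discriminant which is not
a zero divisor. By Theorem~\ref{thm:B}, every continuous automorphism of
$\Gamma$ is the restriction of a semilinear automorphism of its trace
algebra.

The extra automorphisms found in \cite{BBM} occur over square-zero
extensions of a field on which $\rho$ acts trivially. There the residual
group has type $G_2$ and is reducible on $\fg$. Every discriminant is
nilpotent, so Theorem~\ref{thm:B} places no restriction on these
automorphisms.
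\end{example}

\end{document}
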